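\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{times,amsmath,amssymb,amsthm,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\X}{\mathscr X}
\newcommand{\field}{{\mathsf k}}
\newcommand{\Cartier}{\mathbf C}
\newcommand{\CT}[1]{\mathscr C(#1)}
\DeclareMathOperator{\Der}{Der}

\title[Foliations in mixed characteristic]{First integrals of algebraic foliations in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
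We prove that every algebraic foliation over a discretely valued $p$-adic field can be integrated by quadratures on the whole of a very general residue polydisc, with no hypothesis on the prime, the codimension, or the $p$-curvature. The proof rests on a nonlinear version of the Frobenius antecedent of a differential module, which lifts the Cartier transform of a foliation to characteristic zero.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Algebraic differential equations are much closer to being integrable in characteristic $p>0$ than in characteristic zero. In positive characteristic, a codimension one foliation is always defined by a closed rational $1$-form, see \cite{Pereira} and \cite[Theorem 6.2]{CLLPT}. Mendson and Pereira \cite{MP} built their study of foliations which are not closed under $p$-th powers on this fact and on its extension, by Touzet, to arbitrary codimension. Over the complex numbers, on the other hand, a very general foliation of degree at least two on the projective plane has no Liouvillian first integral \cite{Jouanolou,Singer}.

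We show that the integrability seen modulo $p$ persists over $p$-adic fields. Let $\F$ be a foliation of codimension $q$ on the generic fiber of a smooth scheme over a complete discrete valuation ring $V$ of mixed characteristic. The points which reduce to a given point of the special fiber form an open polydisc $D$ of radius one. Where $\F$ has smooth reduction, Cauchy's theorem provides first integrals only on polydiscs of radius $|p|^{1/(p-1)}$, and already for $y'=y$ the solutions converge no further. Nevertheless, the first integral $\log y-x$ of this equation converges on every residue polydisc where $y$ is a unit. Our main result, Theorem \ref{T:main}, says that all algebraic foliations behave in this way. For a very general $D$, with coordinates $t_1,\ldots,t_n$, there are a basis $\omega_1,\ldots,\omega_q$ of the conormal module of $\F$ over $V[[t_1,\ldots,t_n]]$ and functions $h_1,\ldots,h_q$, analytic on the whole of $D$, such that
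\[
    dh_i\equiv\omega_i \mod (\omega_1,\ldots,\omega_{i-1})\qquad\text{for } i=1,\ldots,q .
\]
In particular, $\F$ is defined on $D$ by an analytic submersion $D\to\mathbb A^q$. In codimension one, it is defined by a closed $1$-form with integral coefficients and without zeros. The theorem applies to every foliation on a complex projective space, at every prime.

The first part of the paper constructs the tool behind this result. A linear $p$-adic differential equation whose generic radius of convergence is large enough is the pull-back, under a lift of Frobenius, of another equation called its Frobenius antecedent \cite{ChristolDwork}, \cite[Chapter 10]{Kedlaya}. Theorem \ref{T:antecedent} shows that every foliation has an antecedent, with no condition on the radius, once the lift of Frobenius is allowed to be partial and to depend on the foliation. The closest nonlinear results known to us are those of Sheng \cite{Sheng}, for foliations in characteristic $p$ with zero or nilpotent $p$-curvature. Over the Witt vectors, the antecedent of a foliation with $p$-dense reduction lifts the Cartier transform introduced in \cite{MP}. It follows that a $p$-dense foliation, of any codimension, lifts at the generic point if, and only if, its Cartier transform does (Corollary \ref{C:lift}).

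The second part iterates this construction and proves the main theorem. It then draws two further consequences. A codimension one foliation has either a bounded first integral or a canonical $p$-adic transversely affine structure (Theorem \ref{T:affine}). Every algebraic Hamiltonian system is Liouville integrable on a very general residue polydisc (Theorem \ref{T:Hamilton}). The first integrals obtained here depend on $p$. We make no claim about complex first integrals, and our results do not decide the conjecture of Ekedahl, Shepherd-Barron, and Taylor discussed in \cite[Section 8]{MP}.

\section{Foliations on Gauss rings}
This section sets up the notation. Throughout the paper, $V$ is a complete discrete valuation ring of characteristic zero, with uniformizer $\pi$ and perfect residue field $\field$ of characteristic $p>0$.

\subsection{Gauss rings}\label{SS:Gauss}
A \emph{Gauss ring} of dimension $n$ is a $V$-algebra $A$ which is a complete discrete valuation ring with uniformizer $\pi$, and whose residue field $K$ satisfies $[K:K^p]=p^n$. The main example comes from a smooth irreducible $V$-scheme $\X$ of finite type with irreducible special fiber $X$. The completion of the local ring of $\X$ at the generic point of $X$ is the Gauss ring of $\X$.

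Elements $z_1,\ldots,z_n\in A$ are \emph{coordinates} if they lift a $p$-basis of $K$. In this case $K$ is formally \'etale over the polynomial ring $\field[z]$, see \cite[Theorem 26.8]{Matsumura}. By flatness, $A/\pi^N$ is formally \'etale over $(V/\pi^N)[z]$ for every $N$. Hence the module $\Omega^1_A$ of continuous differentials over $V$ is free with basis $dz_1,\ldots,dz_n$, and $\Omega^1_A/\pi=\Omega^1_K$. Its dual $T_A$ is the module of $V$-derivations of $A$.

An inclusion of Gauss rings $A\subset A'$ will be called \emph{\'etale} if $A'\otimes_A\Omega^1_A\to\Omega^1_{A'}$ is an isomorphism, and \emph{generically \'etale} if this map becomes an isomorphism after inverting $\pi$. No finiteness is required. In both cases we regard $\Omega^1_A$ as a subset of $\Omega^1_{A'}$, and $T_{A'}$ as a submodule of $A'\otimes_AT_A$. A finite inclusion is generically \'etale, because the two rings have the same dimension and their fraction fields have characteristic zero.

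\subsection{Foliations and solvable frames}
A foliation $\F$ on a Gauss ring $A$ is a direct summand $T_\F\subset T_A$ closed under Lie brackets. Its annihilator $N^*_\F\subset\Omega^1_A$ is a direct summand satisfying $dN^*_\F\subset N^*_\F\wedge\Omega^1_A$. The ranks of $T_\F$ and $N^*_\F$ are the dimension and the codimension of $\F$. A first integral is a function $f$ with $df\in N^*_\F$, and it is non-constant if $df\neq0$. The same definitions apply to $K$, and we write $\overline\F$ for the reduction of $\F$ modulo $\pi$.

A foliation on the generic fiber of $\X$ induces, by saturation, a foliation on the Gauss ring of $\X$. Similarly, the pull-back of $\F$ under a generically \'etale inclusion $A\subset A'$ is defined by the saturation of $A'N^*_\F$. When the inclusion is \'etale we keep the name $\F$ for it.

Given $1$-forms $\omega_1,\omega_2,\ldots$, we write $(\omega_{<i})$ for the ideal of the exterior algebra generated by $\omega_1,\ldots,\omega_{i-1}$. If these forms are part of a basis, a form $\beta$ lies in $(\omega_{<i})$ exactly when $\beta\wedge\omega_1\wedge\cdots\wedge\omega_{i-1}=0$. Membership can then be tested over any larger ring of coefficients.

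\begin{dfn}
A solvable frame of $\F$ is a basis $\omega_1,\ldots,\omega_q$ of $N^*_\F$ such that $d\omega_i\in(\omega_{<i})$ for every $i$.
\end{dfn}

This is the classical condition for integrability by quadratures, cf.\ \cite{Basarab}.

\begin{lemma}\label{L:normalize}
Let $\alpha_1,\ldots,\alpha_q\in N^*_\F$ be a basis of $N^*_\F[1/\pi]$. There are a basis $\omega_1,\ldots,\omega_q$ of $N^*_\F$ and integers $e_i\ge0$ such that $\alpha_i\equiv\pi^{e_i}\omega_i \bmod (\omega_{<i})$. If $\alpha_1,\ldots,\alpha_s$ are part of a basis of $N^*_\F$, we can take $\omega_i=\alpha_i$ for $i\le s$. If $d\alpha_i\in(\alpha_{<i})$ over $A[1/\pi]$ for every $i$, then $\omega_1,\ldots,\omega_q$ is a solvable frame.
\end{lemma}
\begin{proof}
Let $L_i$ be the saturation of the span of $\alpha_1,\ldots,\alpha_i$. The module $L_i/L_{i-1}$ is free of rank one, so the class of $\alpha_i$ is $\pi^{e_i}$ times a generator. Let $\omega_i\in L_i$ lift this generator. Under the last assumption, the ideal $(\alpha_{<i})=(\omega_{<i})$ over $A[1/\pi]$ is stable under $d$ and contains $d\alpha_i$. Hence it contains $d\omega_i$.
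\end{proof}

\subsection{Ultrapowers}
Fix a non-principal ultrafilter $\U$ on $\mathbb N$. Let $A^\U$ be the quotient of $A^{\mathbb N}$ by the ideal of sequences tending to zero along $\U$. It is $\pi$-adically complete and separated, it has no $\pi$-torsion, and $A^\U/\pi$ is the ultrapower of the field $K$. A $p$-basis of $K$ is also a $p$-basis of this ultrapower. Therefore $A^\U$ is a Gauss ring and $A\subset A^\U$ is \'etale.

Every sequence of functions or forms on $A$ defines a function or form on $A^\U$, which we call its \emph{$\U$-limit}. Taking $\U$-limits commutes with $d$ and with products, takes bases to bases, and does not depend on the first terms of the sequence. A generically \'etale inclusion $A\subset A'$ induces a generically \'etale inclusion $A^\U\subset A'^{\,\U}$ with the same Jacobian matrix.

\subsection{The generic polydisc}\label{SS:polydisc}
We use the several variables form of Dwork's generic disc, cf.\ \cite{DworkRobba}. Let $\field'$ be a perfect field containing $K$, and set $V'=V\otimes_{W(\field)}W(\field')$. Choose coordinates $z_i$ on $A$, and elements $c_i\in V'$ with the same residues. By formal \'etaleness, there is a unique morphism of $V$-algebras
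\[
    A\longrightarrow B=V'[[t_1,\ldots,t_n]],\qquad z_i\mapsto c_i+t_i,
\]
which lifts $K\subset\field'$. It is universal among the lifts of $A\to\field'$ to complete noetherian local $V'$-algebras with residue field $\field'$. Thus $B$ is independent of the coordinates and functorial in $A$. Its module of continuous differentials over $V'$ is $B\otimes_A\Omega^1_A$. Notice that every non-zero element of $A$ is a power of $\pi$ times a unit of $B$.

The \emph{generic polydisc} of $A$ over $\field'$ is $D=\{|t_1|,\ldots,|t_n|<1\}$, and $\mathcal O(D)$ is the ring of series in $V'[1/\pi][[t]]$ which converge on $D$. If $A$ is the Gauss ring of $\X$, then $B$ is the completed local ring of $\X_{V'}$ at the $\field'$-point given by $K\subset\field'$.

\part{Frobenius antecedents of foliations}

\section{Toral coordinates in positive characteristic}\label{S:toral}
In this section we show that a foliation in characteristic $p$ always has commuting generators whose common generalized kernel is the field of first integrals. Let $K$ be a field with $[K:K^p]<\infty$, let $\G$ be a foliation of dimension $r$ on $K$, and let $K_1\supset K^p$ be its field of first integrals. Write $[K:K_1]=p^m$.

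\subsection{Relatively closed forms}
The following lemma is due to Touzet \cite[Propositions 4.5 and 4.7]{MP}. We recall the short proof.

\begin{lemma}\label{L:Touzet}
The annihilator of $T_\G$ in $\Omega^1_{K/K_1}$ has a basis $\theta_1,\ldots,\theta_{m-r}$ of closed forms.
\end{lemma}
\begin{proof}
Choose $r$ functions whose differentials restrict to a basis of the dual of $T_\G$. The dual basis of $T_\G$ consists of commuting derivations. These derivations and their iterated $p$-th powers all commute, so their $K$-span is closed under brackets and $p$-th powers. By Jacobson's correspondence \cite[Chapter IV, \S8]{Jacobson}, this span is $\Der_{K_1}(K)$. Hence our basis of $T_\G$ extends to a commuting basis of $\Der_{K_1}(K)$. The dual basis of $\Omega^1_{K/K_1}$ consists of closed forms.
\end{proof}

\subsection{Toral coordinates}
We call $x_1,\ldots,x_r\in K^\times$ \emph{leaf coordinates} if their differentials restrict to a basis of the dual of $T_\G$. They determine a basis $v_1,\ldots,v_r$ of $T_\G$ by the rule
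\begin{equation}\label{E:dual}
    v_i(x_j)=\delta_{ij}x_j .
\end{equation}
The $v_i$ commute, since their brackets lie in $T_\G$ and kill every $x_j$. We say that the leaf coordinates are \emph{toral} if every element of $K$ which is killed by some power of each $v_i$ belongs to $K_1$.

\begin{prop}\label{P:toral}
Every foliation on $K$ has toral leaf coordinates.
\end{prop}
\begin{proof}
Let $y_1,\ldots,y_m$ be a $p$-basis of $K$ over $K_1$. The complex $\Omega^\bullet_{K/K_1}$ is the tensor product of the de Rham complexes of the extensions $K_1(y_j)/K_1$. Its cohomology is therefore the exterior algebra over $K_1$ on the classes of the forms $dy_j/y_j$.

The classes of $\theta_1,\ldots,\theta_{m-r}$ are linearly independent over $K_1$. Indeed, if $\sum a_i\theta_i=df$ with $a_i\in K_1$, then $f$ is a first integral. So $df=0$ in $\Omega^1_{K/K_1}$, and all the $a_i$ vanish. We can thus choose $x_1,\ldots,x_r$ among the $y_j$ so that the form of top degree
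\[
    \mu=\frac{dx_1}{x_1}\wedge\cdots\wedge\frac{dx_r}{x_r}\wedge\theta_1\wedge\cdots\wedge\theta_{m-r}
\]
is not exact. In particular $\mu\neq0$, and the $x_i$ are leaf coordinates. The contraction $i_{v_i}\mu$ is a product of closed forms, so $d(g\,i_{v_i}\mu)=v_i(g)\mu$ for every $g\in K$. It follows that none of the equations $v_i(g)=1$ has a solution in $K$.

Suppose that $f\notin K_1$ is killed by a power of each $v_i$. Apply to $f$ a monomial in the $v_i$ of maximal degree such that the result $f'$ is not in $K_1$. Then all the $v_i(f')$ belong to $K_1$, and one of them is non-zero. For this index, $g=f'/v_i(f')$ satisfies $v_i(g)=1$, a contradiction.
\end{proof}

\section{Frobenius antecedents}
We now return to mixed characteristic. We construct the antecedent of a foliation (Subsection \ref{SS:antecedent}) and study what happens when the construction is repeated (Subsection \ref{SS:towers}).

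\subsection{Existence}\label{SS:antecedent}
In the linear theory, the antecedent is obtained by averaging over the $p$-th roots of unity \cite[Chapter 10]{Kedlaya}. Here the role of the average is played by a Fitting projector.

\begin{thm}\label{T:antecedent}
Let $\F$ be a foliation on a Gauss ring $A$, and let $K_1\subset K$ be the field of first integrals of $\overline\F$. There exist a Gauss ring $A_1\subset A$ with residue field $K_1$ and a foliation $\F_1$ on $A_1$ such that
\begin{enumerate}
    \item the ring $A$ is finite over $A_1$, and $\F$ is the pull-back of $\F_1$;
    \item $T_\F\subset\pi\,(A\otimes_{A_1}T_{\F_1})$; and
    \item every first integral of $\F$ belongs to $A_1$.
\end{enumerate}
\end{thm}
\begin{proof}
Lift toral leaf coordinates of $\overline\F$ to units $x_1,\ldots,x_r$ of $A$. Equation (\ref{E:dual}) defines a commuting basis $v_1,\ldots,v_r$ of $T_\F$.

Say that an endomorphism $v$ of a $V$-module $M$ has the Fitting property if the localization map $M\to M[v^{-1}]$ is surjective and its kernel is killed by some power $v^e$. Then $M=\ker v^e\oplus v^eM$, and $v$ is bijective on the second summand. By the snake lemma, this property passes to extensions. Each $v_i$ has it on $K$, where it is a $K_1$-linear endomorphism of a finite-dimensional space. Hence $v_i$ has it on $A/\pi^N$ for every $N$.

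Let $P_i$ be the resulting projector of $A/\pi^N$ onto the generalized kernel of $v_i$. The decomposition is functorial, so the $P_i$ commute with one another and are compatible as $N$ varies. Their product defines a $V$-linear projector of $A$ with image
\[
    A_1=\{f\in A \ ;\ \lim_{l\to\infty}v_i^l(f)=0\text{ for every } i\}.
\]
This set contains the first integrals, is stable under the $v_i$, and is a $V$-subalgebra by Leibniz' rule. As a direct summand of $A$, it is $\pi$-adically complete and satisfies $A_1\cap\pi A=\pi A_1$. Moreover, $A_1/\pi A_1$ is the image of $P_1\cdots P_r$ on $K$, which equals $K_1$ because the coordinates are toral. Therefore $A_1$ is a Gauss ring. Since $K$ is finite over $K_1$, the ring $A$ is finite over $A_1$.

The restrictions of $v_1,\ldots,v_r$ to $A_1$ are commuting derivations. They are linearly independent, because $A_1\subset A$ is generically \'etale. The saturation of their span defines a foliation $\F_1$ whose pull-back is $\F$. Finally, $v_i$ kills $K_1$, so $v_i(A_1)\subset\pi A_1$. This means that the restriction of $v_i$ lies in $\pi T_{\F_1}$.
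\end{proof}

We will call $(A_1,\F_1)$ a \emph{Frobenius antecedent} of $\F$.

\subsection{Towers}\label{SS:towers}
A \emph{tower} for $\F$ is a sequence of generically \'etale inclusions of Gauss rings
\[
    A=A_0\supset A_1\supset A_2\supset\cdots
\]
with foliations $\F_m$ on $A_m$, such that $\F_0=\F$, each $\F_m$ is the pull-back of $\F_{m+1}$, and $T_{\F_m}\subset\pi(A_m\otimes T_{\F_{m+1}})$. By Theorem \ref{T:antecedent}, every foliation has a tower.

Let $K_m$ be the residue field of $A_m$. For $j\le m$, let $s(j,m)$ be the rank of
\[
    K_j\otimes_{K_m}\Omega^1_{K_m}\longrightarrow\Omega^1_{K_j}.
\]
It is non-increasing in $m$ and non-decreasing in $j$. Hence the integers $s_j=\min_m s(j,m)$ form a bounded non-decreasing sequence. We call their eventual value $s$ the \emph{stable rank} of the tower. It counts the directions which the tower does not contract.

A tower of stable rank $s$ is \emph{split} if there are $u_1,\ldots,u_s\in\bigcap_m A_m$ whose differentials are linearly independent in $\Omega^1_{K_0}$. They are then linearly independent in every $\Omega^1_{K_m}$. The rings $A_m^\U$ of any tower form again a tower, with the same integers $s(j,m)$, which we call its ultrapower.

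\begin{lemma}\label{L:split}
If $s_{j_0}=s$, then the tower $(A_m^\U,\F_m)_{m\ge j_0}$ is split.
\end{lemma}
\begin{proof}
For each $m\ge j_0$ we have $s(j_0,m)\ge s$. So we can choose $s$ elements of $A_m$ whose differentials are independent in $\Omega^1_{K_{j_0}}$. Their $\U$-limits belong to every $A_j^\U$, and their differentials remain independent modulo $\pi$.
\end{proof}

\begin{lemma}\label{L:contraction}
In a split tower, $u_1,\ldots,u_s$ are first integrals of every $\F_j$. Moreover, given $j$ and $N$, for all sufficiently large $m$ we have
\begin{equation}\label{E:contraction}
    \Omega^1_{A_m}\subset\sum_{i=1}^sA_j\,du_i+\pi^N\Omega^1_{A_j}.
\end{equation}
\end{lemma}
\begin{proof}
If $v\in T_{\F_j}$ then $v(A_m)\subset\pi^{m-j}A_j$ for every $m\ge j$. Thus $v(u_i)=0$.

The existence of the $u_i$ forces $s_j=s$ for every $j$. Hence, for large $m$, the image of $K_j\otimes\Omega^1_{K_m}$ in $\Omega^1_{K_j}$ is spanned by the $du_i$. This is (\ref{E:contraction}) for $N=1$. The general case follows by applying this case $N$ times in succession.
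\end{proof}

\section{Lifts of foliations and the Cartier transform}
This section identifies the reduction of a Frobenius antecedent. It is not needed for the proof of the main theorem. We assume here that $V=W(\field)$ and $\pi=p$.

\subsection{Reduction of the antecedent}
The Cartier operator $\Cartier$ is the additive map from closed $1$-forms on $K$ to $\Omega^1_K$ whose kernel consists of the exact forms and which satisfies $\Cartier(f^pg^{p-1}dg)=f\,dg$.

A foliation $\G$ of codimension $q$ on $K$ is \emph{$p$-dense} if its field of first integrals is $K^p$. By Lemma \ref{L:Touzet}, $N^*_\G$ then has a basis $\theta_1,\ldots,\theta_q$ of closed forms. Every closed form in $N^*_\G$ is a $K^p$-linear combination of them, and the \emph{Cartier transform} $\CT\G$ is the distribution defined by $\Cartier(\theta_1),\ldots,\Cartier(\theta_q)$, see \cite[Subsection 4.5]{MP}. These $q$ forms are linearly independent. Indeed, a relation $\sum g_i\Cartier(\theta_i)=0$ gives $\sum g_i^p\theta_i=df$, where $f$ is a first integral and so $df=0$.

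\begin{prop}\label{P:Cartier}
Let $\F$ be a foliation on $A$ with $p$-dense reduction, and let $(A_1,\F_1)$ be a Frobenius antecedent. The isomorphism $K\to K^p$, $f\mapsto f^p$, takes $\CT{\overline\F}$ to $\overline{\F_1}$.
\end{prop}
\begin{proof}
Let $a,b\in A_1$ have residues $f^p,g^p$. Write $b=\tilde g^{\,p}+pc$ with $\tilde g,c\in A$. Then $p^{-1}a\,db$ belongs to $\Omega^1_A$ and reduces to $f^p(g^{p-1}dg+d\overline c)$. This is a closed form, and $\Cartier$ takes it to $f\,dg$.

By additivity, for every $\alpha\in\Omega^1_{A_1}$ the form $\alpha/p$ reduces to a closed form, whose image under $\Cartier$ corresponds to $\overline\alpha\in\Omega^1_{K^p}$. If $\alpha\in N^*_{\F_1}$ then $\alpha/p\in N^*_\F$. Hence the conormal space of $\overline{\F_1}$ corresponds to a subspace of that of $\CT{\overline\F}$. Both have dimension $q$.
\end{proof}

\subsection{A criterion for liftability}
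Mendson and Pereira proved that the Cartier transform of a $p$-dense codimension one foliation which lifts modulo $p^2$ is integrable when $p>2$ \cite[Theorem 7.3]{MP}. For lifts to $A$, we obtain a necessary and sufficient condition in every codimension.

\begin{cor}\label{C:lift}
A $p$-dense foliation $\G$ on $K$ lifts to a foliation on $A$ if, and only if, $\CT\G$ is a foliation which lifts to $A$.
\end{cor}
\begin{proof}
By formal \'etaleness, the isomorphism $K\to K^p$ lifts to an isomorphism $A\to A_1$ which is semilinear over $W(\field)$. So Proposition \ref{P:Cartier} shows that the condition is necessary.

Conversely, suppose that a foliation on $A$ is defined by lifts $\alpha_i=\sum_la_{il}dz_l$ of the forms $\Cartier(\theta_i)$. For any $\xi_1,\ldots,\xi_n\in A$ there is a lift of Frobenius $\varphi:A\to A$ with $\varphi(z_l)=z_l^p+p\xi_l$. We have
\[
    p^{-1}\varphi^*\alpha_i\equiv\sum_la_{il}^pz_l^{p-1}dz_l+d\Big(\sum_la_{il}^p\xi_l\Big)\mod p .
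\]
The first sum on the right has the same image under $\Cartier$ as $\theta_i$, so it differs from $\theta_i$ by an exact form. The matrix $(a_{il}^p)$ has rank $q$ modulo $p$. We can therefore choose the $\xi_l$ so that $p^{-1}\varphi^*\alpha_i$ reduces to $\theta_i$ for every $i$. These forms generate a direct summand of $\Omega^1_A$, which is integrable because the $\alpha_i$ form an integrable system.
\end{proof}

\begin{ex}
For every $j\ge1$, the closed form $\theta_j=y^{p^j-1}dy+z^{p^j}x^{p^j-1}dx$ defines a foliation on $\field(x,y,z)$ which does not lift to the Gauss ring.
\end{ex}
\begin{proof}
We have $\Cartier(\theta_j)=\theta_{j-1}$, and $\theta_0=dy+z\,dx$ is not integrable. Since $\theta_j\wedge\theta_{j-1}\neq0$, Cartier's formula \cite[Lemma 4.16]{MP} shows that the foliation defined by $\theta_j$ is $p$-dense. Apply Corollary \ref{C:lift} $j$ times.
\end{proof}

The case $j=1$ is the variant of Miyaoka's example given in \cite[Example 7.1]{MP}. For $j\ge2$ the first Cartier transform is integrable.

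\part{Integration by quadratures}

\section{Existence of solvable frames}
A form coming from a high level of a tower varies slowly. In this section we use this observation to construct solvable frames on all the levels at once.

\begin{prop}\label{P:frames}
Let $(A_m,\F_m)$ be a split tower of codimension $q$ foliations. Its ultrapower carries, for every $j$, a solvable frame $\omega^{(j)}_1,\ldots,\omega^{(j)}_q$ of $\F_j$ such that $\omega^{(j)}_i=du_i$ for $i\le s$ and, for suitable integers $c_{j,i}\ge0$,
\begin{equation}\label{E:compatible}
    \omega^{(j)}_i\equiv\pi^{c_{j,i}}\,\omega^{(0)}_i\mod(\omega^{(0)}_{<i}).
\end{equation}
\end{prop}
\begin{proof}
Fix $m$, and choose a basis $\alpha_1,\ldots,\alpha_q$ of $N^*_{\F_m}$ with $\alpha_i=du_i$ for $i\le s$. Set $L=N^*_{\F_0}$. We claim that, after reordering $\alpha_{s+1},\ldots,\alpha_q$, there are a basis $\omega_1,\ldots,\omega_q$ of $L$, with $\omega_i=du_i$ for $i\le s$, and integers $0\le e_1\le\cdots\le e_q$ such that
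\begin{equation}\label{E:pivot}
    \pi^{e_i}\omega_i=\alpha_i+\sum_{l<i}a_{il}\alpha_l,\qquad a_{il}\in A_0 .
\end{equation}
This is Gaussian elimination. Set $e_i=0$ for $i\le s$, and subtract multiples of the $du_i$ from the remaining forms to move them into a complement $L'$ of $\sum A_0du_i$ in $L$. Among the resulting forms, take one which is least divisible by $\pi$, and write it as $\pi^{e_{s+1}}\omega_{s+1}$ with $\omega_{s+1}\in L'-\pi L'$. The others lie in $\pi^{e_{s+1}}L'$. Subtracting multiples of the chosen form moves them into $\pi^{e_{s+1}}L''$, where $L''$ is a complement of $A_0\omega_{s+1}$ in $L'$. Continuing in this way proves the claim.

Suppose now that $m$ is so large that (\ref{E:contraction}) holds for $j=0$ and a given $N$. Fix $i>s$ and set $I=(\omega_{<i})$. By (\ref{E:pivot}), each $\alpha_l$ is an $A_0$-linear combination of $\pi^{e_1}\omega_1,\ldots,\pi^{e_l}\omega_l$. Therefore $\alpha_l\in I$ for $l<i$, and
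\[
    N^*_{\F_m}\subset I+\pi^{e_i}\Omega^1_{A_0},\qquad \Omega^1_{A_m}\subset I+\pi^N\Omega^1_{A_0}.
\]
The integrability of $\F_m$ says that $d\alpha_l\in N^*_{\F_m}\wedge\Omega^1_{A_m}$. Hence $d\alpha_l\in I+\pi^{e_i+N}\Omega^2_{A_0}$ for every $l$. Differentiating (\ref{E:pivot}), we obtain $\pi^{e_i}d\omega_i\in I+\pi^{e_i+N}\Omega^2_{A_0}$. The quotient of the exterior algebra by $I$ is a free module, so
\begin{equation}\label{E:almost}
    d\omega_i\in(\omega_{<i})+\pi^N\Omega^2_{A_0}.
\end{equation}

Put $\omega^{(0)}_i=\omega_i$. For $1\le j\le m$, let $\omega_1^{(j)},\ldots,\omega_q^{(j)}$ be the basis of $N^*_{\F_j}$ obtained from $\alpha_1,\ldots,\alpha_q$ by Lemma \ref{L:normalize}. These bases satisfy (\ref{E:compatible}), with exponents $c_{j,i}\ge0$ which may depend on $m$. But $\sum_ic_{j,i}$ is the length of $L/A_0N^*_{\F_j}$, which does not depend on $m$. Thus each $c_{j,i}$ is constant on a set of $m$ belonging to $\U$.

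Take $\U$-limits in $m$. We obtain bases over the rings $A_j^\U$ which satisfy (\ref{E:compatible}). Since $N$ tends to infinity with $m$, Equation (\ref{E:almost}) shows that the basis of level zero is a solvable frame. By (\ref{E:compatible}), the same holds for the bases of all the other levels.
\end{proof}

\begin{cor}\label{C:frames}
Let $\F$ be a foliation on a Gauss ring $A$. Then $\F$ has a solvable frame over an \'etale extension of $A$. Moreover, for every $N$ there is a basis $\omega_1,\ldots,\omega_q$ of $N^*_\F$ over $A$ itself such that $d\omega_i\in(\omega_{<i})+\pi^N\Omega^2_A$ for every $i$.
\end{cor}
\begin{proof}
Take a tower for $\F$ and pass twice to its ultrapower. By Lemma \ref{L:split} and Proposition \ref{P:frames}, some $\F_{j_0}$ acquires a solvable frame. Lemma \ref{L:normalize} turns it into a solvable frame of $\F$ over $(A^\U)^\U$. Finally, a basis satisfying the stated congruences over an ultrapower is the $\U$-limit of a sequence in which $\U$-almost all terms are bases satisfying them.
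\end{proof}

\begin{ex}
Let $\omega=a\,dx+b\,dy$ with $a,b\in\mathbb Z[x,y]$. For every prime power $p^N$ there is $f\in\mathbb Z[x,y]$, not divisible by $p$, such that $d(f\omega)\equiv0\bmod p^N$.
\end{ex}
\begin{proof}
We may assume that $p$ does not divide $\omega$. Corollary \ref{C:frames} gives an integrating factor $f_1/f_2$ modulo $p^N$, where neither polynomial is divisible by $p$. Multiply it by $f_2^{p^N}$.
\end{proof}

\section{First integrals on residue polydiscs}
A solvable frame reduces the integration of a foliation to successive quadratures. Each of them takes place along the fibers of the previous integrals, over which we have no a priori control. We will perform the quadratures on small domains at every level of a tower (Subsection \ref{SS:small}), and then patch the results (Subsection \ref{SS:patch}).

\subsection{Quadratures on small polydiscs}\label{SS:small}
Let $\Lambda$ be a ring of formal power series over $V'$ in finitely many variables, and write $\Lambda\langle y\rangle$ for the $\pi$-adic completion of $\Lambda[y]$. In the next lemma, all differentials are relative to $\Lambda$.

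\begin{lemma}\label{L:small}
Let $w=(w_1,\ldots,w_d)$, and let $\theta_1,\ldots,\theta_l$ be part of a basis of the module of $1$-forms on $\Lambda[[w]]$, with $d\theta_i\in(\theta_{<i})$ for every $i$. Set $C=\Lambda\langle w/p^2\rangle$. There are $\eta_1,\ldots,\eta_d\in C$ such that $C=\Lambda\langle\eta_1,\ldots,\eta_d\rangle$ and, over $C$,
\[
    p^2d\eta_i\equiv\theta_i\mod(\theta_{<i})\qquad\text{for } i\le l.
\]
\end{lemma}
\begin{proof}
Let $H\supset\Lambda[[w]]$ be the ring of Hurwitz series, that is, of series $\sum a_\nu w^\nu/\nu!$ with $a_\nu\in\Lambda$. Call $W_1,\ldots,W_d\in H$ Hurwitz coordinates if they have no constant term and their linear part is invertible over $\Lambda$. By the chain rule, $H$ is then also the ring of Hurwitz series in $W_1,\ldots,W_d$.

Suppose that we have Hurwitz coordinates with $dW_a\equiv\theta_a\bmod(\theta_{<a})$ over $H$ for every $a<i$. Then $(\theta_{<i})=(dW_{<i})$, and
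\[
    \theta_i\equiv\sum_{a\ge i}f_a\,dW_a\mod(dW_{<i}),\qquad f_a\in H.
\]
By assumption, the sum is a closed form in the variables $W_i,\ldots,W_d$. Its primitive $g$ which vanishes on $W_i=\cdots=W_d=0$ is a Hurwitz series. Since $\theta_1,\ldots,\theta_i$ are part of a basis and $\Lambda$ is local, some $f_a(0)$ is a unit. After reordering we may assume that $a=i$, and replace $W_i$ by $g$. By induction, we obtain Hurwitz coordinates with $dW_i\equiv\theta_i\bmod(\theta_{<i})$ for all $i\le l$.

Set $y=w/p^2$ and $\eta_i=W_i/p^2$. The $p$-adic valuation of $\nu!$ is at most $|\nu|-1$ when $\nu\neq0$. Hence $H\subset C$, and the coefficient of $y^\nu$ in $\eta_i$ is divisible by $p^{|\nu|-1}$. So the $\eta_i$ belong to $C$, and modulo $\pi$ they are obtained from $y$ by an invertible linear transformation. This implies that $C=\Lambda\langle\eta\rangle$.
\end{proof}

\subsection{First integrals on the generic polydisc}\label{SS:patch}
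The patching below is an instance of the classical Mittag-Leffler procedure.

\begin{thm}\label{T:generic}
Let $\F$ be a foliation of codimension $q$ on a Gauss ring $A$. There exist an \'etale extension $A'$ of $A$, a solvable frame $\omega_1,\ldots,\omega_q$ of $\F$ over $A'$, and analytic functions $h_1,\ldots,h_q$ on the generic polydisc of $A'$ such that
\[
    dh_i\equiv\omega_i\mod(\omega_{<i})\qquad\text{for every } i.
\]
\end{thm}
\begin{proof}
Take a tower for $\F$ and pass twice to its ultrapower, keeping the notation $(A_m,\F_m)$. From some level $j_0$ on, the tower is now split and carries frames as in Proposition \ref{P:frames}. Fix a perfect field $\field'\supset K_0$. Let $B_m$ and $D_m$ be the power series ring and the polydisc attached to $A_m$ in Subsection \ref{SS:polydisc}. The local morphism $B_{j_0}\to B_0$ defines an analytic map $D_0\to D_{j_0}$. A solution for $\F_{j_0}$ therefore pulls back to a solution for $\F$, after normalizing the frame by Lemma \ref{L:normalize} and dividing $h_i$ by $\pi^{e_i}$. So we may assume that $j_0=0$. Put $\omega_i=\omega_i^{(0)}$, and $h_i=u_i$ for $i\le s$.

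\smallskip
\emph{Step 1. Coordinates.}
Let $\Lambda=V'[[u_1-c_1,\ldots,u_s-c_s]]$, where $c_i\in V'$ has the same residue as $u_i$. The maps $B_{j+1}\to B_j$ are local morphisms of $\Lambda$-algebras. Complete $u$ to coordinates $(u,z_j)$ on $A_j$, where $z_j$ is an $(n-s)$-tuple. Choose a local retraction $\varepsilon:B_0\to\Lambda$, and set $w_j=z_j-\varepsilon(z_j)$. Then $B_j=\Lambda[[w_j]]$, and the kernel of $\varepsilon$ on $B_j$ is generated by $w_j$. Hence, for $m\ge j$,
\begin{equation}\label{E:transition}
    w_m=M_{m,j}\,w_j+(\text{terms of order at least two in }w_j),
\end{equation}
with all coefficients in $\Lambda$. The matrix $M_{m,j}$ is the image under $\varepsilon$ of the Jacobian matrix $\partial z_m/\partial z_j$, whose determinant is a non-zero element of $A_j$. So $M_{m,j}$ is invertible over $\Lambda[1/\pi]$. By Lemma \ref{L:contraction}, for fixed $j$ and large $m$ we also have $M_{m,j}\equiv0\bmod\pi$.

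It follows that the ring $E=\Lambda[1/\pi][[w_j]]$ does not depend on $j$. By (\ref{E:transition}), the rings $C_j=\Lambda\langle w_j/p^2\rangle$ form a decreasing sequence of subrings of $E$. We regard $C_j[1/\pi]$ as a Banach algebra with unit ball $C_j$.

\smallskip
\emph{Step 2. Every element of $\bigcap_jC_j[1/\pi]$ is analytic on $D_0$.}
Fix $0<\rho<1$. Let $|\cdot|_\rho$ be the Gauss norm on the closed polydisc of radius $\rho$ in the coordinates $(u-c,w_0)$. The elements of $\Lambda$ have norm at most one. Let $\delta_j$ be the maximum of the norms of the components of $w_j$. Equation (\ref{E:transition}) gives $\delta_{j+1}\le\delta_j\le\rho$ and, for fixed $j$ and large $m$,
\[
    \delta_m\le\max(|\pi|\delta_j,\delta_j^2)\le\max(|\pi|,\rho)\,\delta_j .
\]
Thus $\delta_m$ tends to zero. As soon as $\delta_m\le|p|^2$, every element of $C_m[1/\pi]$ converges on the closed polydisc of radius $\rho$.

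\smallskip
\emph{Step 3. Local solutions.}
From now on we work modulo $du_1,\ldots,du_s$, that is, with differentials relative to $\Lambda$. Apply Lemma \ref{L:small} to $\omega^{(j)}_{s+1},\ldots,\omega^{(j)}_q$, and index the resulting generators of $C_j$ as $\eta_{j,s+1},\ldots,\eta_{j,n}$. For $s\le i\le q$ consider the closed subalgebra
\[
    R_{j,i}=\Lambda\langle\eta_{j,s+1},\ldots,\eta_{j,i}\rangle[1/\pi]\subset C_j[1/\pi].
\]
In particular, $R_{j,s}=\Lambda[1/\pi]$. By (\ref{E:compatible}), the forms $d\eta_{j,s+1},\ldots,d\eta_{j,i}$ span the same $E$-module as $\omega_{s+1},\ldots,\omega_i$. Since we are in characteristic zero, $R_{j,i}$ consists of the elements of $C_j[1/\pi]$ whose differentials lie in this module. Therefore $R_{j+1,i}\subset R_{j,i}$.

For $s<i\le q$, the function $g_{j,i}=p^2\pi^{-c_{j,i}}\eta_{j,i}$ satisfies $dg_{j,i}\equiv\omega_i\bmod(\omega_{<i})$. Consequently,
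\begin{equation}\label{E:shear}
    g_{j+1,i}-g_{j,i}\in R_{j,i-1}.
\end{equation}

\smallskip
\emph{Step 4. The algebra $R_{j+1,i}$ is dense in $R_{j,i}$.}
This is clear for $i=s$. For $i>s$, the closure of $R_{j+1,i}$ is a closed subalgebra of $R_{j,i}$ which contains $g_{j+1,i}$ and, by induction, $R_{j,i-1}$. By (\ref{E:shear}) it contains $g_{j,i}$. So it equals $R_{j,i}$.

\smallskip
\emph{Step 5. Patching.}
Fix $i>s$. We choose recursively $f_j\in g_{j,i}+R_{j,i-1}$ such that
\[
    f_{j+1}-f_j\in\pi^jC_j .
\]
This is possible because $f_j-g_{j+1,i}$ lies in $R_{j,i-1}$ by (\ref{E:shear}), and can be approximated by elements of $R_{j+1,i-1}$ by Step 4. For $j\ge l$ we have $C_j\subset C_l$. Hence $(f_j)_{j\ge l}$ converges in $C_l[1/\pi]$, to a limit $h_i$ which does not depend on $l$. By Step 2, $h_i$ is analytic on $D_0$. All the $f_j$ lie in the closed set $g_{0,i}+R_{0,i-1}$, and so does $h_i$. Therefore $dh_i\equiv\omega_i\bmod(\omega_{<i})$.
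\end{proof}

\subsection{Very general residue polydiscs}\label{SS:very general}
Assume now that $\field$ is algebraically closed and uncountable. Let $\X$ be a smooth irreducible $V$-scheme of finite type with irreducible special fiber $X$. For $x\in X(\field)$ we have $\widehat{\mathcal O}_{\X,x}\simeq V[[t_1,\ldots,t_n]]$. The residue polydisc $D_x$ is the corresponding open polydisc of radius one. A property holds for \emph{very general} $x$ if it holds outside a countable union of proper closed subsets of $X$.

\begin{thm}\label{T:main}
Let $\F$ be a foliation of codimension $q$ on the generic fiber of $\X$. For very general $x\in X(\field)$, there exist $1$-forms $\omega_1,\ldots,\omega_q$ on $\widehat{\mathcal O}_{\X,x}$, which are part of a basis and define $\F$, and functions $h_1,\ldots,h_q\in\mathcal O(D_x)$ such that
\[
    dh_i\equiv\omega_i\mod(\omega_1,\ldots,\omega_{i-1})\qquad\text{for every } i.
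\]
In particular, $(h_1,\ldots,h_q):D_x\to\mathbb A^q$ is a submersion which defines $\F$.
\end{thm}
\begin{proof}
Shrinking $\X$ around the generic point of $X$, we may assume that it is affine, with \'etale coordinates $z_1,\ldots,z_n$, and that $\F$ is defined by part of a basis of $\Omega^1_{\X/V}$. These data involve finitely many elements of $V=W(\field)[\pi]$. So they are defined, together with the Eisenstein polynomial of $\pi$, over $V_0=W(\field_0)[\pi]$ for some countable algebraically closed field $\field_0\subset\field$. Let $\X_0$ be the resulting model, and let $L_0$ be the function field of its special fiber.

An embedding $\iota$ of $L_0$ in a perfect field $L$ is an $L$-point of $\X_0$. The completed local ring at this point, after base change to $V_L=V_0\otimes_{W(\field_0)}W(L)$, is $V_L[[t]]$. Here $t_i$ is $z_i$ minus the Teichm\"uller lift of its value. This description is functorial in $(L,\iota)$.

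Theorem \ref{T:generic}, applied to the Gauss ring of $\X$, gives forms $\omega_i$ and functions $h_i$ with the required properties for one pair $(\field',\iota)$. They have countably many coefficients. Hence they are defined over $V_L[1/\pi]$ for a countable perfect field $L$ with $L_0\subset L\subset\field'$. The required properties are identities between power series and conditions on the valuations of their coefficients. They are therefore preserved by every embedding of $L$ in a perfect field.

The special fiber of $\X_0$ has countably many proper closed subsets. So a very general $x\in X(\field)$ lies over its generic point, and defines an embedding $L_0\to\field$ over $\field_0$. Since $\field$ is algebraically closed and uncountable, this embedding extends to $L$. The theorem follows.
\end{proof}

\begin{remark}
A foliation on $\mathbb P^n_{\mathbb C}$ is defined over a finitely generated field. For every prime $p$, this field embeds in a finite extension of $W(\field)[1/p]$. Theorem \ref{T:main} then applies with $\X=\mathbb P^n_V$, and no good reduction of the foliation is needed. It covers, for instance, Jouanolou's foliations and the Painlev\'e equations.
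\end{remark}

\subsection{Special polydiscs}
In Theorem \ref{T:main} it is not enough to assume that the reduction of $\F$ is smooth at the chosen point.

\begin{ex}
Let $\lambda\in V$ have residue outside $\mathbb F_p$. The foliation defined by $x\,dy-\lambda y\,dx$ has no non-constant first integral on the residue polydisc of $(1,0)$.
\end{ex}
\begin{proof}
Put $x=1+t$. A formal first integral has the form $\sum_ja_jy^j(1+t)^{-j\lambda}$. For $j>0$ we have $j\lambda\notin\mathbb Z_p$, so the binomial series $(1+t)^{-j\lambda}$ has radius of convergence less than one \cite[Chapter IV, \S7]{DGS}.
\end{proof}

\section{Transversely affine structures}
The frames obtained so far depend on choices, and are defined over an extension of the Gauss ring. In codimension one there is a canonical structure behind them, defined over the Gauss ring itself.

\subsection{The canonical structure}
Let $\omega$ generate the conormal module of a codimension one foliation $\F$ on $A$. A transversely affine structure for $\F$ is given by a closed $1$-form $\eta$ with $d\omega=\eta\wedge\omega$. Replacing $\omega$ by $f\omega$ replaces $\eta$ by $\eta+df/f$. For rational forms on the complex plane, the existence of $\eta$ is equivalent to the existence of a Liouvillian first integral \cite{Singer}.

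We call $\eta\in\Omega^1_A$ \emph{logarithmic} if it is a $\pi$-adic limit of forms $df/f$ with $f\in A^\times$. Such a form is closed. Limits of this kind are familiar from Dwork's work on the hypergeometric equation \cite{Dwork}.

\begin{thm}\label{T:affine}
At least one of the following assertions holds.
\begin{enumerate}
    \item\label{I:bounded} The foliation $\F$ has a non-constant first integral in an \'etale extension of $A$, and hence a bounded one on the generic polydisc.
    \item\label{I:affine} There exists a unique logarithmic form $\eta\in\Omega^1_A$ such that $d\omega=\eta\wedge\omega$.
\end{enumerate}
\end{thm}
\begin{proof}
Assume that (\ref{I:bounded}) fails, and take a tower for $\F$. By Lemmas \ref{L:split} and \ref{L:contraction}, its stable rank is zero. So the tower is split and, for every $N$, we have $\Omega^1_{A_m}\subset\pi^N\Omega^1_A$ when $m$ is large.

Let $\alpha_m$ generate $N^*_{\F_m}$, with $\alpha_0=\omega$. Write $\alpha_{m+1}=\pi^{e_m}a_m\alpha_m$ with $a_m\in A_m^\times$, and $d\alpha_m=\gamma_m\wedge\alpha_m$ with $\gamma_m\in\Omega^1_{A_m}$. Then
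\[
    d\omega=\Big(\gamma_m-\sum_{j<m}\frac{da_j}{a_j}\Big)\wedge\omega .
\]
Both $\gamma_m$ and $da_m/a_m$ tend to zero in $\Omega^1_A$. Hence $\eta=-\sum_{j\ge0}da_j/a_j$ is a logarithmic form with $d\omega=\eta\wedge\omega$.

If $\eta'$ is another one, then $\eta-\eta'$ lies in $N^*_\F$ and is the limit of a sequence $df_m/f_m$ with $f_m\in A^\times$. The $\U$-limit $f$ of the $f_m$ is a unit satisfying $df=f(\eta-\eta')$. It is a first integral of $\F$ in $A^\U$. So $df=0$ and $\eta=\eta'$.
\end{proof}

\subsection{An example}
A condition on a single singular point can be enough to exclude the first alternative.

\begin{ex}
Let $V=W(\field)$ and $\omega=a\,dx/x+b\,dy/y$, with $a,b\in V[x,y]$. If the residues of $a(0)$ and $b(0)$ are linearly independent over $\mathbb F_p$, then Assertion (\ref{I:bounded}) of Theorem \ref{T:affine} fails and Assertion (\ref{I:affine}) holds.
\end{ex}
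\begin{proof}
Work modulo $p$, and allow $a$ and $b$ to be rational functions regular at the origin. The vector field $v=bx\partial_x-ay\partial_y$ is tangent to the foliation, and $\omega(v^p)$ takes the value $a(0)b(0)^p-b(0)a(0)^p\neq0$ at the origin. So the foliation is $p$-dense, and $\omega/\omega(v^p)$ is closed \cite[Proposition 4.4]{MP}. This closed form still satisfies the hypothesis. So does its image under $\Cartier$, since $\Cartier$ preserves logarithmic poles and replaces the values of the two coefficients at the origin by their $p$-th roots. Thus all the iterated Cartier transforms of $\overline\F$ are $p$-dense. This remains true after an \'etale extension $A'$ of $A$.

By Proposition \ref{P:Cartier}, a tower of successive antecedents over $A'$ has residue fields $K'_{m+1}=(K'_m)^p$. Hence $\Omega^1_{A'_m}\subset p^m\Omega^1_{A'}$. A first integral belongs to every $A'_m$ by Theorem \ref{T:antecedent}, and so it is constant.
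\end{proof}

\section{Hamiltonian vector fields}
In characteristic $p$, the $p$-th power of a Hamiltonian vector field tends to produce an additional first integral, see \cite{BK} and \cite[Proposition 8.5]{MP}. We end with a counterpart of this phenomenon in characteristic zero. We keep the assumptions of Subsection \ref{SS:very general}.

\begin{thm}\label{T:Hamilton}
Assume that $\X$ has relative dimension $2d$. Let $\sigma$ be a closed rational $2$-form on its generic fiber with $\sigma^d\neq0$, and let $H$ be a rational function with $dH\neq0$. For very general $x\in X(\field)$ there is an analytic submersion $(h_1,\ldots,h_d):D_x\to\mathbb A^d$ such that
\[
    \{h_i,h_j\}=\{h_i,H\}=0\qquad\text{for all } i,j.
\]
\end{thm}
\begin{proof}
Work on the Gauss ring of $\X$ and its \'etale extensions. Call a foliation $\G$ coisotropic if $T_\G$ contains its $\sigma$-orthogonal $T_\G^\perp$. In this case, for $a,b\in T_\G^\perp$ and $c\in T_\G$, we have $0=d\sigma(a,b,c)=-\sigma([a,b],c)$. Therefore $T_\G^\perp$ defines a foliation $\G^\perp$.

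The foliation $\G_1$ defined by $dH$ is coisotropic of codimension one. Suppose that we have a coisotropic foliation $\G_i\subset\G_1$ of codimension $i<d$. By Corollary \ref{C:frames}, after an \'etale extension $\G_i^\perp$ has a solvable frame $\omega_1,\omega_2,\ldots$. Since $\G_i^\perp\neq\G_i$, there is a first index $l$ such that $\omega_l$ does not vanish on $T_{\G_i}$. Let $\G_{i+1}$ be the intersection of $\G_i$ with the foliation defined by $\omega_1,\ldots,\omega_l$. It has codimension one in $\G_i$ and contains $\G_i^\perp$. A hyperplane in a symplectic vector space is coisotropic, so $\G_{i+1}$ is coisotropic.

We arrive at a Lagrangian foliation $\G_d$. Its conormal module contains $dH$ and is isotropic for the Poisson bivector. The functions given by Theorem \ref{T:generic} for $\G_d$ thus have the required properties on the generic polydisc. We pass to very general points as in the proof of Theorem \ref{T:main}, including $\sigma$ and $H$ among the data defined over $V_0$.
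\end{proof}

\end{document}
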